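\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Surface groups and minimal subgroups of $PD_3$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Poincar\'e duality in the top degree alone characterizes surface groups, with no finiteness hypothesis. A finitely generated subgroup of infinite index in a $PD_3$-group has $1$, $2$ or infinitely many relative ends, and the first two cases are those of free groups and surface groups. The minimal non-free subgroups of infinite index are exactly the surface subgroups.
\end{abstract}

\maketitle

The work of Turaev \cite{tu}, Crisp \cite{Cr} and Hillman \cite{Hi12,Hi17} reduces much of the study of $PD_3$-complexes to that of $PD_3$-groups. The main problem is whether these are all 3-manifold groups. (For hyperbolic groups this is Cannon's Conjecture, a proof of which has been announced in \cite{OA}.) To follow the methods of 3-manifold topology one must first find surfaces.

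The known ways of recognizing a surface group begin with a finiteness condition on its relations. Eckmann, M\"uller and Linnell assume that the group is $FP$ \cite{EM,EL}, and Bowditch that it is $FP_2$ \cite{Bo04}. The algebraic core theorem of Kapovich and Kleiner finds surface groups in every one-ended $FP_2$ subgroup of infinite index in a $PD_3$-group \cite{KK}. However, the subgroups that one meets, such as the edge groups of splittings, are only known to be finitely generated. Kapovich and Kleiner expected finite generation to suffice, and this is also the subject of Questions 11 and 14 of \cite{HiQ}.

We shall give a criterion which assumes nothing about the number of relations. Call a module {\it small\/} if it is finitely generated as an abelian group. Our main result is Theorem 5 in \S4:

\smallskip
{\it A finitely generated group $K$ with $c.d.K\leq2$ is free or a surface group if and only if, for every module $M$, each class in $H_2(K;M)$ comes from a small submodule of $M$.}
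\smallskip

\noindent It follows that any group $K$ for which the functors $H_2(K;-)$ and $H^0(K;-)$ are isomorphic is a surface group (Corollary 6). In \S5 we obtain the following consequences (Theorem 7 and Corollary 8), where $\tilde e(G,H)$ is the number of relative ends, in the sense of Kropholler and Roller \cite{KR}.

\smallskip
{\it Let $H$ be a finitely generated subgroup of infinite index in a $PD_3$-group $G$. Then $\tilde e(G,H)$ is $1$ if $H$ is free, $2$ if $H$ is a surface group and $\infty$ otherwise. If $H$ is not free, but its finitely generated subgroups of infinite index are, then $H$ is a surface group.}
\smallskip

\noindent Neither $G$ nor $H$ is assumed to be finitely presentable. The last assertion is false for finitely generated groups in general, as Ol'shanskii's torsion free monsters show. These results confirm the expectation of \cite{KK} for subgroups whose neighbourhoods each have finitely many deep complementary components. They do not prove it for all subgroups, and we describe what is left at the end of \S5.

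The proof turns the failure of $FP_2$ against itself. If $K$ is not $FP_2$ then it is a limit of acylindrically hyperbolic groups. These have quotients in which a given homology class dies, and this lets us approximate $K$ by groups of the form $F/R'$, with $F$ free. We show that the group rings of such groups embed in division rings. Hence so does $\Z K$, and this implies that $K$ is $FP_2$ after all. The last step follows an argument of Jaikin-Zapirain and Linton \cite{JZL}.

\section{notation and major cited results}

A {\it surface group\/} is the fundamental group of a closed aspherical surface. Homology has coefficients in right modules. Throughout, $F$ is the free group on a finite set $S$. If $R$ is normal in $F$ and $\Gamma=F/R$ then $R^{ab}=R/R'$ is a left $\Z\Gamma$-module, and $[r]$ denotes the class of $r\in R$. The Fox derivatives give an exact sequence
\[
0\to R^{ab}\to\Z\Gamma^S\to\Z\Gamma\to\Z\to0,
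\]
and so
\begin{equation}\label{h2}
H_2(\Gamma;M)=\mathrm{Ker}(M\otimes_\Gamma R^{ab}\to M^S).
\end{equation}
The group $\Gamma$ is $FP_2$ if and only if $R^{ab}$ is finitely generated, and $c.d.\Gamma\leq2$ if and only if $R^{ab}$ is projective.

Let $\cR$ be a finite subset of $R$, and let $J=(\partial r/\partial s)$ be the $\cR\times S$ matrix of Fox derivatives. The right module
\[
Q_\cR(\Gamma)=\Z\Gamma^{\cR}/J\,\Z\Gamma^S
\]
has generators $e_r$, for $r\in\cR$, and relations $\sum_re_rJ_{rs}=0$. By (\ref{h2}), the element
\[
u_\cR(\Gamma)=\sum_{r\in\cR}e_r\otimes[r]
\]
lies in $H_2(\Gamma;Q_\cR(\Gamma))$. It is natural under passage to quotients of $\Gamma$. We shall use the following interpretation of this class.

\smallskip
\noindent(L) {\sl If $u_\cR(\Gamma)=0$ then the projection $F\to\Gamma$ lifts to a homomorphism $\psi:F\to F/R'$ which kills $\cR$.}
\smallskip

\noindent Indeed, if $u_\cR(\Gamma)=0$ there are $x_s\in R$ with $[r]=\sum_sJ_{rs}[x_s]$ for all $r\in\cR$. Let $\psi(s)=x_s^{-1}sR'$. Then $\psi(r)$ is the element $[r]-\sum_sJ_{rs}[x_s]=0$ of $R/R'$.

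We shall also need the following results.
\begin{enumerate}
\item[(A)] (Stallings \cite{St}, Strebel \cite{Str})
{\sl A finitely generated group of cohomological dimension $\leq1$ is free. A subgroup of infinite index in a $PD_3$-group has cohomological dimension $\leq2$.}

\item[(B)] (Bowditch \cite{Bo04}, with \cite{EM,EL})
{\sl If $K$ is torsion free and $FP_2$, and $H^2(K;\F_pK)$ is finite and nonzero for some prime $p$, then $K$ is a surface group.}

\item[(C)] (Linnell \cite{Li}; see Lemma 10.39 of \cite{Lu})
{\sl If the $\ell^2$-kernel of every finite matrix over $\C E$ has integral von Neumann dimension then $\C E$ embeds in a division ring.}

\item[(D)] (Theorem 17 of \cite{Ge}, with Theorem H of \cite{BBF})
{\sl Let $\Gamma$ act on a $CAT(0)$ cube complex. Let $D_1$ and $D_2$ be half-spaces such that $g^nD_1\subsetneq D_2\subsetneq D_1$ for some $g\in\Gamma$ and $n\geq1$. Suppose that no hyperplane crosses both of their bounding hyperplanes, and that the stabilizers of these two hyperplanes meet trivially. Then $\Gamma$ is virtually cyclic or acylindrically hyperbolic.}
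\end{enumerate}
Say that a subgroup $T$ of a group $B$ is {\it ample\/} in $B$ if it is not virtually cyclic, and has an element of infinite order which lies in a virtually cyclic, hyperbolically embedded subgroup of $B$.
\begin{enumerate}
\item[(E)] (Lemma 7.1 and Theorem 1.4 of \cite{Os}; Propositions 4.28 and 4.35 of \cite{DGO})
{\sl An infinite normal subgroup of an acylindrically hyperbolic group is ample. If $T$ is ample in $\Gamma$ and $B$ is hyperbolic relative to $\Gamma$ then $T$ is ample in $B$.}

\item[(F)] (Theorem 1.5 of \cite{Hu})
{\sl Let $B$ be finitely generated and torsion free, let $T$ be ample in $B$ and let $\Phi\subset B$ be finite. Then there is an epimorphism $B\to H$ which is injective on $\Phi$ and maps $T$ onto $H$.}
\end{enumerate}
In (F) the subgroup $T$ is suitable in the sense of \cite{Hu}. For by Theorems 1.1 and 1.4 of \cite{Os} it is non-elementary for an acylindrical action of $B$ on a hyperbolic Cayley graph, and there are no nontrivial finite subgroups for it to normalize.

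\section{free abelianized extensions}

The next lemma extends Linnell's theorem for free groups, which is the case $R=1$. As in \cite{Li}, integers arise from perturbations of finite rank. Here these come from varying a connection on the Cayley graph of $F/R$ along finitely many edges.

\begin{lemma}
Let $R$ be any normal subgroup of $F$, and let $E=F/R'$. Then $\C E$ embeds in a division ring.
\end{lemma}

\begin{proof}
We shall verify the hypothesis of (C). Let $H=F/R$. The Cayley graph of $H$ has edge set $\mathcal E=H\times S$, where $(v,s)$ runs from $v$ to $vs$. Let $\Omega=(S^1)^{\mathcal E}$, with its Haar probability measure. If $\theta:\mathcal E\to\C^\times$ has modulus 1 on all but finitely many edges then
\[
(\rho_\theta(s)\xi)(v)=\theta(v,s)\xi(vs)
\]
defines a representation of $F$ on $\ell^2(H)$. For $x\in F$, the value of $\rho_\theta(x)\xi$ at $v$ is $\xi(vx)$ times the monomial in $\theta$ given by the 1-chain which $x$ traces from $v$. This chain is 0 if and only if $x\in R'$. Hence $\rho_\theta$ factors through $E$, and
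\[
x\mapsto\int_\Omega\langle\rho_\theta(x)\delta_1,\delta_1\rangle\,d\theta
\]
is the canonical trace on $\C E$.

Let $A$ be an $m\times n$ matrix over $\C E$. Let $W(\theta)\leq\ell^2(H)^n$ be the kernel of $\rho_\theta(A)$, let $\Pi(\theta)$ be the orthogonal projection onto it, and let $p(\theta)$ be the trace of the $n\times n$ block of $\Pi(\theta)$ at the vertex 1. The spectral measure of $A^*A$ is determined by its moments, and so
\[
\dim_{\mathcal N(E)}\mathrm{Ker}(A)=\int_\Omega p(\theta)\,d\theta.
\]
We shall show that $p$ differs from a constant integer by the divergence of an invariant random flow on the graph.

Regard $\rho_\theta(A)$ as an infinite matrix whose entries are Laurent polynomials in the coordinates of $\theta$. Each row is supported on finitely many vertices, and each vertex is in the support of finitely many rows. Each coordinate occurs in boundedly many rows, with bounded exponents.

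Fix a finite set $Z\subset\mathcal E$ and the values of $\theta\in\Omega$ outside $Z$, and let the remaining coordinates $z\in(\C^\times)^Z$ vary. Choose a finite set $\Delta\subset H$ which contains the support of every row involving $z$. The space $U$ of elements of $W(z)$ which vanish on $\Delta$ is independent of $z$. So is the space $V$ of vectors in $U^\perp$ which are annihilated by all rows not supported in $\Delta$. Restriction to $\Delta$ is injective on $V$, so $V$ is finite dimensional. We have an orthogonal sum
\[
W(z)=U\oplus W_0(z),
\]
where $W_0(z)\leq V$ is the kernel of a finite matrix of Laurent polynomials. Let $k$ be its generic dimension. There is a polynomial map $w:\C^Z\to\bigwedge^kV$ whose coordinates have no common factor, such that $w(z)$ spans $\bigwedge^kW_0(z)$ outside a proper algebraic subset. It is unique up to a nonzero scalar. For $e\in Z$ put
\[
j_e=\frac{\partial\log\|w\|}{\partial\log|z_e|}.
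\]
Enlarging $\Delta$ adds a constant orthogonal summand to $W_0(z)$, and does not change $j_e$. The common zeros of the coordinates of $w$ have codimension $\geq2$, so the coordinates still have no common factor when some of the variables are given generic values. Thus $j_e$ agrees almost everywhere with the function on $\Omega$ obtained by taking $Z=\{e\}$.

When $Z=\{e\}$ the degree $d$ of $w$ is bounded in terms of $A$ alone, by Cramer's rule. We have
\[
\log\|w(z)\|=\int_\C\log|z-\zeta|\,d\mu(\zeta)+\text{constant},
\]
where $\mu$ is the pullback of the Fubini--Study measure, and has mass $d$. Its density is a constant multiple of the squared Hilbert--Schmidt norm of $\partial\Pi/\partial z$. Hence
\[
j_e(\theta)=\int_\C\mathrm{Re}\frac{\theta_e}{\theta_e-\zeta}\,d\mu(\zeta)
\]
is measurable on $\Omega$. If $|z|=1$ then
\[
\mathrm{Re}\frac z{z-\zeta}=\frac12+\frac{1-|\zeta|^2}{2|z-\zeta|^2},
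\]
whose absolute value has mean at most 1 on the circle. Therefore $j_e$ is integrable. The construction is equivariant under left translation by $H$, and so $\int_\Omega j_{(v,s)}$ does not depend on $v$.

Now let $Z$ be any finite set containing the edges at the vertex 1. Take $\Delta$ to contain 1, and the support of every row whose support contains 1. For $t\in\C^\times$ let $D_t$ be the operator which multiplies the coordinates at 1 by $t$. It fixes $U$ pointwise and preserves $V$. Let $t\cdot z$ be obtained from $z$ on multiplying the edges which leave 1 by $t$, and those which enter 1 by $t^{-1}$. Then $\rho_{t\cdot z}=D_t\rho_zD_t^{-1}$, and so $W_0(t\cdot z)=D_tW_0(z)$. By the uniqueness of $w$,
\[
w(t\cdot z)=\chi(t)\,({\textstyle\bigwedge^k}D_t)w(z),
\]
where $\chi(t)$ is independent of $z$. The function $\chi$ is a Laurent polynomial with no zeros in $\C^\times$, and $\chi(1)=1$. Hence $\chi(t)=t^\nu$ for some $\nu\in\Z$. Taking logarithms of norms and differentiating along the real axis at $t=1$ gives
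\begin{equation}\label{div}
\sum_{s\in S}\big(j_{(1,s)}-j_{(s^{-1},s)}\big)-p=\nu,
\end{equation}
for almost all $z\in(S^1)^Z$.

The left side of (\ref{div}) is a fixed measurable function on $\Omega$. We have shown that it is almost everywhere an integer, and essentially independent of any given finite set of coordinates. By Kolmogorov's zero-one law it is almost everywhere constant. The sum over $S$ has integral 0, and so $\int_\Omega p$ is an integer.
\end{proof}

\section{killing homology classes}

We first kill a class in a larger group. The construction is a simple form of relative hyperbolization (cf.\ \cite{Be}), based on the cube complexes of Davis \cite{Da}.

\begin{lemma}
Let $\Gamma$ be a finitely generated torsion free group, let $A$ be a trivial module and let $\lambda\in H_2(\Gamma;A)$. Then $\Gamma$ is a subgroup of a finitely generated torsion free group $B$ which is hyperbolic relative to $\Gamma$, and such that $\lambda$ has image $0$ in $H_2(B;A)$.
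\end{lemma}

\begin{proof}
Choose a finite connected simplicial 2-complex $Z$ and a map $Z\to K(\Gamma,1)$ which is onto on fundamental groups, and such that $\lambda$ is the image of a cycle $c=\sum a_\sigma\sigma$ on $Z$. After subdivision we may assume that $Z$ is a flag complex with no empty squares \cite{PS}. Let $I$ be its vertex set. Let $Y$ be the union of the faces of $[0,1]^I$ whose sets of directions are empty or span simplices of $Z$. Every vertex of $Y$ has link $Z$. When its cubes are made into sufficiently small regular hyperbolic cubes, all the links are $CAT(1)$. (See Appendix I.6 of \cite{Da}.)

Let $Y_0$ be the complement of an open conical neighbourhood of the origin, so that the frontier of $Y_0$ is $Z$. Let $B$ be the quotient of $\pi_1(Y_0)$ by the normal closure of the kernel of $\pi_1(Z)\to\Gamma$. With the usual signs,
\[
\sum_\sigma a_\sigma\prod_{i\in\sigma}[0,1]\times\prod_{i\notin\sigma}(\{0\}-\{1\})
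\]
is a cubical 3-cycle on $Y$, since $\partial c=0$. The part of it which lies in $Y_0$ has boundary $\pm c$. Hence $\lambda$ has image 0 in $H_2(B;A)$.

The group $B$ is the fundamental group of a complex of groups over $Y$, with group $\Gamma$ at the origin and all other groups trivial. The twisting elements are given by a cocycle defining the $\Gamma$-cover $\widetilde Z\to Z$, and the local development at the origin is the cone on $\widetilde Z$. Closed geodesics in $\widetilde Z$ project to closed geodesics in $Z$, so $\widetilde Z$ is $CAT(1)$. By Theorem III.$\mathcal C$.4.17 of \cite{BH}, $\Gamma$ embeds in $B$, and $B$ acts on a $CAT(-1)$ cube complex $\widetilde Y$ with quotient $Y$. Edge stabilizers are trivial, and every point stabilizer is trivial or conjugate to $\Gamma$. Finite subgroups fix points, so $B$ is torsion free.

The 1-skeleton of $\widetilde Y$ is hyperbolic. The links are flag complexes, so a circuit of length $n$ bounds a disc made of at most $n^2$ squares. Each edge lies in boundedly many squares, and so in only finitely many circuits of length $n$. Thus the 1-skeleton is a fine hyperbolic graph, and $B$ is hyperbolic relative to $\Gamma$ \cite{Bo12}.
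\end{proof}

\begin{lemma}
Let $\Gamma$ be a finitely generated, torsion free, acylindrically hyperbolic group, $T$ a nontrivial normal subgroup and $\Phi$ a finite subset of $\Gamma$. Let $A$ be a trivial module and let $\lambda\in H_2(\Gamma;A)$. Then there is an epimorphism $\Gamma\to H$ which is injective on $\Phi$, maps $T$ onto $H$ and sends $\lambda$ to $0$ in $H_2(H;A)$.
\end{lemma}

\begin{proof}
Let $B$ be as in Lemma 2. Then $T$ is ample in $B$, by (E). Restrict to $\Gamma$ the epimorphism $B\to H$ given by (F).
\end{proof}

\section{groups of dimension two}

We shall say that a group $K$ {\it has small second homology\/} if, for every module $M$, each element of $H_2(K;M)$ is in the image of $H_2(K;L)$ for some small submodule $L\leq M$.

Suppose that $K=F/N$ is nontrivial, that $c.d.K\leq2$ and that $K$ has small second homology. Then $K$ is torsion free, and $P=N^{ab}$ is projective. We begin with two observations.
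\begin{enumerate}
\item[(i)] If $L$ is a small module and $k\in K\setminus\{1\}$ then $L$ is annihilated by $q(k)$, for some monic polynomial $q$. The element $q(k)$ is not a zero divisor in $\Z K$, since $\Z K$ is free over the domain $\Z\langle k\rangle$.
\item[(ii)] If $\cR\subset N$ is finite then $u_\cR(K)$ comes from a small submodule $L_\cR\leq Q_\cR(K)$. For every homomorphism $f:P\to\Z K$, the element $\sum_re_rf([r])$ is the image of $u_\cR(K)$ under $1\otimes f$, and so lies in $L_\cR$.
\end{enumerate}

The next lemma uses the covers of wreath products which are given by graph products, as in \cite{Co}.

\begin{lemma}
Let $K=F/N$ have small second homology and $c.d.K\leq2$, and suppose that $K$ is not $FP_2$. Let $\cR\subset N$ be finite. Then there is a normal subgroup $R$ of $F$ with $\cR\subset R\subsetneq N$ and such that $F/R$ is torsion free and acylindrically hyperbolic.
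\end{lemma}

\begin{proof}
Write $P$ as a direct summand of a free module. Since $P$ is not finitely generated, infinitely many coordinates are nonzero on $P$. Hence there are a homomorphism $f:P\to\Z K$ and an element $n\in N$ such that $f([r])=0$ for all $r\in\cR$ and $f([n])\not=0$. By (i) and (ii), applied to $\cR\cup\{n\}$, there are a non-zero-divisor $q\in\Z K$ and elements $\omega_s\in\Z K$ such that
\[
f([r])q=\sum_{s\in S}\frac{\partial r}{\partial s}\,\omega_s
\qquad\text{for all } r\in\cR\cup\{n\}.
\]
Thus the homomorphism $F\to\Z K\rtimes K$ given by $s\mapsto(\omega_s,s)$ kills $\cR$, and sends $n$ to $(\alpha,1)$, where $\alpha=f([n])q\not=0$.

Let $\mathcal F$ be the free group on symbols $x_v$, for $v\in K$, with $K$ acting by left translation of the indices. Its abelianization is $\Z K$. Lift the above homomorphism to $F\to\mathcal F\rtimes K$. There is a finite set $V\subset K$ such that the image of $\cR$ lies in the commutator subgroup of $\langle x_v\mid v\in V\rangle$. Let $\Lambda$ be the locally finite graph with vertex set $K$ in which $kv$ is joined to $kv'$, for all $k\in K$ and all distinct $v,v'\in V$. Let $A_\Lambda$ be the corresponding right-angled Artin group. We obtain a homomorphism
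\[
F\to A_\Lambda\rtimes K.
\]
Its kernel $R$ contains $\cR$, is contained in $N$ and does not contain $n$. Its image $\Gamma$ is torsion free. Since $\Gamma$ maps onto $K$, which is not $FP_2$, it is not virtually cyclic.

Since $K$ is infinite there is a $k\in K$ such that the supports of $\alpha$ and $k\alpha$ are at distance $\geq3$ in $\Lambda$. The product of the image of $n$ with a suitable $\Gamma$-conjugate is an element $g\in\Gamma\cap A_\Lambda$ with abelianization $\alpha+k\alpha$. Choose $v$ in the support of $\alpha$ and $v'$ in the support of $k\alpha$. Then $x_v$ and $x_{v'}$ each have nonzero exponent sum in $g$, and so occur in its cyclically reduced form.

The group $A_\Lambda\rtimes K$ acts on the universal cover of the Salvetti complex of $A_\Lambda$. The hyperplanes of this $CAT(0)$ cube complex are labelled by the vertices of $\Lambda$, and hyperplanes which cross have adjacent labels. A combinatorial axis of $g$ meets a hyperplane $J_1$ labelled $v$, then a hyperplane $J_2$ labelled $v'$, and then $g^mJ_1$, for some $m\geq1$. These three hyperplanes are disjoint, and so bound nested half-spaces as in (D). No hyperplane crosses both $J_1$ and $J_2$, since the links of $v$ and $v'$ are disjoint.

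Since $K$ acts freely on the labels, the stabilizers of $J_1$ and $J_2$ lie in $A_\Lambda$. They are contained in conjugates of the subgroups generated by the links of $v$ and $v'$, respectively. The retraction of $A_\Lambda$ onto the first of these subgroups is injective on each conjugate of the first, and kills each conjugate of the second. Hence the two stabilizers meet trivially, and (D) applies.
\end{proof}

We can now prove the main theorem.

\begin{theorem}
Let $K$ be a finitely generated group with $c.d.K\leq2$. Then $K$ has small second homology if and only if it is free or a surface group.
\end{theorem}

\begin{proof}
If $K$ is free then $H_2(K;-)=0$. If $K$ is a surface group with orientation character $w$ then $H_2(K;M)\cong\mathrm{Hom}_K(\Z^w,M)$. In each case $K$ has small second homology.

Conversely, suppose that $K=F/N$ is nontrivial and has small second homology. We shall show first that $K$ is $FP_2$. Assume that it is not.

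For each $i\geq1$ let $\cR_i$ be the set of elements of $N$ of length $\leq i$, and let $\Gamma_i=F/\langle\langle\cR_i\rangle\rangle$. Then $K=\varinjlim\Gamma_i$. Fix $m$, and write $\cR$, $Q$, $u$ and $L$ for $\cR_m$, $Q_\cR$, $u_\cR$ and $L_\cR$. Thus $u(K)$ is the image of a class in $H_2(K;L)$. We regard $L$ as a $\Gamma_i$-module through $K$.

Since $L$ is small, it is described by finitely many additive relations, together with the action of $S$ on finitely many generators. Since $Q(K)=\varinjlim Q(\Gamma_i)$, the inclusion of $L$ lifts to a $\Gamma_i$-homomorphism $L\to Q(\Gamma_i)$ for some $i\geq m$. Homology commutes with direct limits of groups and modules. After increasing $i$ we may therefore assume that $u(\Gamma_i)$ is the image of a class in $H_2(\Gamma_i;L)$.

By Lemma 4 the projection $\Gamma_i\to K$ factors through a torsion free, acylindrically hyperbolic quotient $\Gamma$ of $\Gamma_i$, with $T=\mathrm{Ker}(\Gamma\to K)$ nontrivial. By naturality there is a $\Gamma$-homomorphism $L\to Q(\Gamma)$ which sends some $\lambda\in H_2(\Gamma;L)$ to $u(\Gamma)$. Let $L_\Gamma$ be the module of coinvariants, and let $\bar\lambda$ be the image of $\lambda$ in $H_2(\Gamma;L_\Gamma)$. Let $\Phi\subset\Gamma$ be the image of the set of words of length $\leq m$. By Lemma 3 there is an epimorphism $\Gamma\to H$ which is injective on $\Phi$, maps $T$ onto $H$ and kills $\bar\lambda$.

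The subgroup $T$ acts trivially on $L$ and maps onto $H$. Hence $H$ acts trivially on the image of $L$ in $Q(H)$, and so the homomorphism $L\to Q(H)$ factors through $L_\Gamma$. Therefore $u(H)$ is the image of $\lambda$ under the composite
\[
H_2(\Gamma;L)\to H_2(\Gamma;L_\Gamma)\to H_2(H;L_\Gamma)\to H_2(H;Q(H)),
\]
and so $u(H)=0$.

Write $H=F/R$, and let $E_m=F/R'$. By (L) there is a homomorphism $\psi_m:F\to E_m$ which lifts $F\to H$ and kills $\cR_m$. A word of length $\leq m$ which is not in $N$ is nontrivial in $\Gamma$, hence in $H$. Thus a word of length $\leq m$ is killed by $\psi_m$ if and only if it is in $N$.

By Lemma 1, each ring $\Z E_m$ embeds in a division ring $D_m$. Let $D$ be a nonprincipal ultraproduct of the $D_m$. Then $D$ is a division ring, and the $\psi_m$ together induce a ring homomorphism $\Z K\to D$. This is injective, since words representing finitely many distinct elements of $K$ have distinct images in $E_m$, for all large $m$.

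By (i), the module $D$ has no nonzero small submodule. Hence $H_2(K;D)=0$, and so $D\otimes_KP$ embeds in $D^S$, by (\ref{h2}). In particular, it is spanned by the images of finitely many elements of $P$. Write $P$ as a direct summand of a free module. All but finitely many coordinates vanish on these elements. They then vanish on $D\otimes_KP$, and hence on $P$, since $\Z K$ embeds in $D$. Thus $P$ is a direct summand of a finitely generated free module, contrary to our assumption.

Therefore $K$ is $FP_2$, and so is $FP$. Choose a finite set $\cR\subset N$ whose image generates $P$. Then $H^2(K;\Z K)$ is the submodule of $Q_\cR(K)$ consisting of the elements $\sum_re_rf([r])$ with $f\in\mathrm{Hom}_K(P,\Z K)$. By (ii), it is a finitely generated abelian group. If it is 0 then $c.d.K\leq1$, and $K$ is free, by (A). Otherwise
\[
H^2(K;\F_pK)\cong H^2(K;\Z K)\otimes\F_p
\]
is finite and nonzero for some prime $p$, and $K$ is a surface group, by (B).
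\end{proof}

The case $H_2(K;-)=0$ says that groups of homological dimension one are locally free, since countable such groups have cohomological dimension $\leq2$. This question was studied in \cite{KLL}. The following consequence strengthens the theorem of Eckmann, M\"uller and Linnell: nothing is assumed about finiteness, or about duality in the middle degree.

\begin{cor}
Let $K$ be a group and $w:K\to\{\pm1\}$ a homomorphism. If the functors $H_2(K;-)$ and $\mathrm{Hom}_K(\Z^w,-)$ are isomorphic then $K$ is a surface group.
\end{cor}

\begin{proof}
The module $\Z^w$ is the direct limit of the modules $\Z^w\otimes_J\Z K$, where $J$ runs over the finitely generated subgroups of $K$. Since homology commutes with direct limits, $\Z^w$ maps nontrivially to one of these modules. The corresponding subgroup $J$ has finite index, and so $K$ is finitely generated. Clearly $K$ has small second homology. It remains to show that $c.d.K\leq2$.

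Write $K=F/N$ and $P=N^{ab}$. Enumerate $N$ as $r_1,r_2,\dots$, and let $Q_n$ and $u_n$ be the module and class associated to $\{r_1,\dots,r_n\}$. The hypothesis gives natural injections $\theta:H_2(K;M)\to M$. Deleting the last coordinate gives a map $Q_{n+1}\to Q_n$ which sends $u_{n+1}$ to $u_n$, and hence $\theta(u_{n+1})$ to $\theta(u_n)$. Every relation of $Q_n$ lifts to one of $Q_{n+1}$. We may therefore choose $\zeta_1,\zeta_2,\dots\in\Z K$ inductively, so that $\theta(u_n)=\sum_{i\leq n}e_{r_i}\zeta_i$ for all $n$. Every class $\sum m_i\otimes[r_i]$ in $H_2(K;M)$ is the image of some $u_n$ under the map $e_{r_i}\mapsto m_i$, and so
\[
\theta\Big(\sum m_i\otimes[r_i]\Big)=\sum m_i\zeta_i.
\]
Taking $M=\Z K$ shows that $[r_i]\mapsto\zeta_i$ defines a homomorphism $P\to\Z K$. Together with the Fox derivatives this gives a map $P\to\Z K^S\oplus\Z K$. By (\ref{h2}) and the injectivity of $\theta$, this map remains injective after tensoring with any $M$. Its cokernel is thus flat and countably presented, and so has projective dimension $\leq1$ \cite{Je}. Hence $P$ is projective.

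Theorem 5 now applies, and $K$ is not free, since $H_2(K;\Z^w)\not=0$.
\end{proof}

\section{$PD_3$-groups}

Let $G$ be a $PD_3$-group, with orientation character $w$, and let $X$ be its Cayley graph with respect to a finite generating set. Let $H$ be a subgroup of infinite index. A set of vertices or edges is {\it $H$-finite\/} if it meets only finitely many $H$-orbits. A {\it neighbourhood\/} of $H$ is an $H$-invariant, $H$-finite set $N$ of vertices containing $H$. A component of the graph $X\setminus N$ is {\it deep\/} if it is not $H$-finite.

Every component is adjacent to $N$, and so there are finitely many $H$-orbits of components. Hence the complement of the union of the deep components is $H$-finite, and there is at least one deep component. The number of relative ends $\tilde e(G,H)$ is the supremum over all $N$ of the number of deep components.

If $M$ is a right $\Z H$-module let $\overline M$ be the left module with $hm=w(h)mh^{-1}$. Shapiro's Lemma and Poincar\'e duality give a natural isomorphism
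\begin{equation}\label{pd}
H_2(H;M)\cong H^1(G;\Z G\otimes_H\overline M).
\end{equation}
An element of the right side is represented by an $H$-equivariant 1-cochain on $X$ with values in $\overline M$, which has $H$-finite support and sums to 0 around every circuit. It is 0 if and only if this cochain is the coboundary of an $H$-equivariant function with $H$-finite support.

\begin{theorem}
Let $H$ be a finitely generated subgroup of infinite index in a $PD_3$-group $G$. Then exactly one of the following holds:
\begin{enumerate}
\item $H$ is free, and $\tilde e(G,H)=1$;
\item $H$ is a surface group, and $\tilde e(G,H)=2$;
\item the complement of some neighbourhood of $H$ has a deep component with infinite $H$-orbit. In particular, $\tilde e(G,H)=\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $M$ to be the module of all functions $H\to\F_2$. Equivariant cochains with values in $\overline M$ correspond to arbitrary cochains with values in $\F_2$, and so (\ref{pd}) gives
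\[
\tilde e(G,H)=1+\dim_{\F_2}H_2(H;M).
\]
(Cf.\ \cite{KR}.) This is 1 if $H$ is free. It is 2 if $H$ is a surface group, for then $H_2(H;M)\cong H^0(H;\overline M)=\F_2$.

Suppose that (3) does not hold, so that the complement of each neighbourhood has finitely many deep components. Since $c.d.H\leq2$, by (A), it will suffice by Theorem 5 to show that $H$ has small second homology.

Let $M$ be any module, and represent a class in $H_2(H;M)$ by a cochain $c$ as above. Then $c=\delta f$ for some function $f:G\to\overline M$. For each $h\in H$ the function $x\mapsto f(hx)-hf(x)$ is a constant $b(h)$. Thus $f$ is equivariant for the affine action $h*m=hm+b(h)$ of $H$ on $\overline M$.

Let $N$ be a neighbourhood of $H$ which contains the vertices of the support of $c$. Then $f$ is constant on each component of $X\setminus N$. The set $V$ of its values on the deep components is finite, nonempty and invariant under the affine action. Hence the differences of elements of $V$ generate, as an abelian group, a small submodule $\overline L$ of $\overline M$. The set $V+\overline L$ is a single coset, and is invariant under the affine action.

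Since $H$ acts freely on $G$, there is a function $f':G\to V+\overline L$ which is equivariant for the affine action and agrees with $f$ on the deep components. Then $f-f'$ is equivariant for the linear action, and has $H$-finite support. Therefore our class is also represented by $\delta f'$, which takes values in $\overline L$. By the naturality of (\ref{pd}) it comes from $H_2(H;L)$.
\end{proof}

Call a finitely generated group {\it minimal non-free\/} if it is not free, but all of its finitely generated subgroups of infinite index are free. Surface groups have this property.

\begin{cor}
A subgroup $H$ of infinite index in a $PD_3$-group is minimal non-free if and only if it is a surface group.
\end{cor}

\begin{proof}
Suppose that $H$ is minimal non-free. Let $N$ be a neighbourhood of $H$ such that $X\setminus N$ has at least two deep components. Let $Y$ be one of these, and let $K$ be its stabilizer in $H$. The edges joining $Y$ to $N$ lie in finitely many $H$-orbits, and an element of $H$ which carries one of them to another is in $K$. Hence the coboundary of the characteristic function of $Y$ has $K$-finite support. Neither $Y$ nor its complement is $K$-finite, and so $H_2(K;\F_2)\not=0$, by (\ref{pd}).

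Thus $K$ is not locally free. A finitely generated non-free subgroup of $K$ has finite index in $H$, and so the orbit of $Y$ is finite. Therefore case (3) of Theorem 7 does not occur, and $H$ is a surface group.
\end{proof}

Recall that a subgroup $K$ of $G$ has {\it codimension one\/} if the graph $K\backslash X$ has more than one end. Such a subgroup gives an action of $G$ on a $CAT(0)$ cube complex with unbounded orbits \cite{Sa}.

\begin{cor}
A $PD_3$-group has no subgroup of codimension one if and only if all of its subgroups of infinite index are locally free.
\end{cor}

\begin{proof}
If $H$ is finitely generated, non-free and of infinite index then $\tilde e(G,H)\geq2$, by Theorem 7. The stabilizer $K$ of one of several deep components has codimension one, by the first paragraph of the previous proof. Conversely, if $K$ has codimension one then it has infinite index and $H_2(K;\F_2)\not=0$, by (\ref{pd}), and so it is not locally free.
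\end{proof}

The case left open is (3) of Theorem 7. It occurs for most subgroups of 3-manifold groups, and the core theorem of \cite{KK} treats it when $H$ is $FP_2$. If a finitely generated non-free subgroup $H$ of infinite index contained no surface group then, by Corollary 8, every finitely generated non-free subgroup of $H$ would contain another with infinite index. We have not been able to exclude this. If $Y_1\supset Y_2\supset\cdots$ are deep components for an increasing sequence of neighbourhoods of $H$, must the sequence of their stabilizers be eventually constant?

\end{document}
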